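\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}[1][Proof]{\par\noindent{\it #1}\,: }
\newcommand{\epf}{\hfill$\square$\par\medskip}

\begin{document}

\title{\bf Stabilization and Observability of Stochastic Schr\"odinger Equations without Geometric Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
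We consider the Schr\"odinger equation on a bounded domain with a nondegenerate random potential that is white in time. We prove that collocated feedback on any set of positive measure stabilizes it at a polynomial rate, in mean square and almost surely. Without noise, the best rate valid in this generality is logarithmic. For data in $H^\sigma$ with $\sigma$ small, the squared norm decays like $t^{-\sigma}$, and this exponent is optimal. We also prove observability from any interior or boundary set of positive measure, in a time proportional to the energy level of the initial state. The main tool is a De Giorgi iteration for operators.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. Primary 93E15; Secondary 93B07, 60H15, 35Q41.

\medskip

\noindent{\bf Key Words}. stochastic Schr\"odinger equation, stabilization by noise, boundary observability, De Giorgi iteration.

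\section{Introduction}

Let $G\subset\R^d$ be a bounded connected open set with $C^2$ boundary $\Gamma$, and let $\alpha\in L^\infty(G;\R)$ be nonzero. A typical choice is the characteristic function of a set of positive measure. Consider the control system
\begin{equation}\label{det}
y_t+i\Delta y=\alpha u,\qquad y|_\Gamma=0,\qquad z=\alpha y .
\end{equation}
Under the feedback $u=-z$, the $L^2$ norm of $y$ decreases.

The speed of this decrease depends on the geometry. If $\Gamma$ is smooth and $|\alpha|$ is bounded below on an open set satisfying the geometric control condition, the decay is exponential \cite{Le92}. In general it is only logarithmic (see \cite{BM,LL,Le96} for results of this type). For example, let $G$ be a disc and let $\alpha$ vanish near $\Gamma$. There are eigenfunctions, with eigenvalues $\lambda\to\infty$, that are $O(e^{-c\sqrt\lambda})$ on the support of $\alpha$. The corresponding solutions keep half of their mass for a time of order $e^{c\sqrt\lambda}$. See \cite{ALM} for observability in the disc.

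L\"u \cite{Lu15} carried the theory of well-posed linear systems over to stochastic equations, with the stochastic Schr\"odinger equation as a main example. He proposed the feedback stabilization of such systems as an open problem. The abstract theory was continued in \cite{LH}, and stabilization results for stochastic parabolic equations appeared recently in \cite{AHR,HLP}. For stochastic Schr\"odinger equations, the observability and controllability theorems of \cite{Lu13a,Lu13b,LZ} impose a multiplier condition on the control region, which is stronger than the geometric control condition. On the other hand, it is classical that sufficiently strong skew-symmetric noise can stabilize a finite dimensional system \cite{ACW}. To our knowledge, it has not been shown that a random potential can remove the logarithmic barrier for \eqref{det}. We show that it does, in every domain and however weak the noise is.

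Let $\{W_k\}$ be finitely or countably many independent standard Brownian motions on a complete filtered probability space. Let $\{b_k\}$ be real functions on $G$ such that, for some $c_b>0$,
\begin{equation}\label{noise}
\sum_k|b_k|^2_{W^{2,\infty}(G)}<\infty,\qquad
\sum_k|b_k(x)-b_k(x')|^2\ge c_b|x-x'|^2\quad\forall\,x,x'\in G.
\end{equation}
This is assumed throughout. An example is $b_k(x)=\varepsilon x_k$ for $k=1,\dots,d$, with any $\varepsilon\ne0$. Some nondegeneracy is necessary, since constant $b_k$ only multiply the solution by a random phase. We study the system
\begin{equation}\label{sys}
\left\{
\begin{array}{ll}
dy+i\Delta y\,dt=\alpha u\,dt+i\sum_kb_ky\circ dW_k(t)&\mbox{in }G\times(0,+\infty),\\[1mm]
y=0&\mbox{on }\Gamma\times(0,+\infty),\\[1mm]
y(0)=y_0&\mbox{in }G,\\[1mm]
z=\alpha y&\mbox{in }G\times(0,+\infty).
\end{array}\right.
\end{equation}
The noise is in the Stratonovich sense. It conserves the $L^2$ norm, so all dissipation comes from the feedback.

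Our main result, Theorem \ref{th-stab}, gives $\gamma>0$ such that the feedback $u=-z$ yields
\begin{equation}\label{intro}
\E\sup_{t\ge0}\,(1+t)^\sigma|y(t)|^2_{L^2(G)}\le C|y_0|^2_{H^\sigma(G)},\qquad 0<\sigma<\gamma .
\end{equation}
A state of energy $\lambda$ is thus absorbed in a time of order $\lambda$. Theorem \ref{th-sharp} shows that neither this time nor the exponent in \eqref{intro} can be improved in the disc. Theorem \ref{th-obs} gives observability on the same time scale from any set of positive measure in $G$ or, if $\Gamma$ is smooth, in $\Gamma$.

The mechanism is that the noise makes the momentum diffuse. A particle of energy $\lambda$ needs a time of order $\lambda$ to leave a trapped region. During this time it crosses $G$ about $\lambda^{3/2}$ times, which is far beyond the range in which one can follow rays. The noise also changes the energy by an amount of order $\lambda$ in the same time. For this reason our iteration needs an absorption estimate with no loss in $\lambda$.

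We obtain it by treating the operator that measures the absorbed mass as a nonnegative supersolution, and applying De Giorgi's method \cite{DG} to it. Spectral subspaces replace level sets, and dimension replaces measure. Several ingredients have known counterparts. De Giorgi's method was combined with velocity averaging and compactness for kinetic equations in \cite{GIMV}, and the averaging argument goes back to \cite{GLPS,Bo}. Barriers are used in place of cutoffs in \cite{CCV}. The truncation inequality for commutators belongs to the theory of noncommutative Dirichlet forms \cite{AH}. We treat the boundary by a Rellich identity, as in the proof of admissibility in \cite{Lu15}.

We use the following notation. Put $H=L^2(G;\mathbb C)$, with norm $|\cdot|$ and inner product linear in the first variable. Let $L=-\Delta$ with $D(L)=H^2(G)\cap H_0^1(G)$, and let $P_\lambda$ be its spectral projection for $[0,\lambda]$. The Hilbert--Schmidt norm is $\|\cdot\|_2$. Initial data are deterministic; random data are handled by conditioning.

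Section \ref{sec2} contains the basic estimates, and Section \ref{sec3} proves the absorption estimate. Sections \ref{sec4} and \ref{sec5} treat stabilization and observability. Section \ref{sec6} lists some open problems.

\section{Formulation and basic properties of the closed-loop system}\label{sec2}

It is useful to allow nonlocal damping. Let $a$ be a self-adjoint operator on $H$ with $0\le a\le MI$, and put $A=iL-a$ on $D(L)$. Consider the It\^o equation
\begin{equation}\label{cl}
dy=\Big(Ay-\frac12\sum_kb_k^2y\Big)dt+i\sum_kb_ky\,dW_k(t),\qquad y(0)=y_0 .
\end{equation}
For $a=\alpha^2$, this is \eqref{sys} with $u=-z$. In this section, $C$ depends only on $G$, $\{b_k\}$ and $M$.

The $b_k$ act boundedly on $H$ and on $D(L)$. Hence \eqref{cl} has a unique mild solution, which is a Markov process, and it is mean-square continuous in $D(L)$ when $y_0\in D(L)$ (see \cite{DPZ}). For $v\in D(L)$, Poincar\'e's inequality gives
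\begin{equation}\label{basic}
|\nabla v|^2=\Im\la Av,v\ra\le|Av||v|,\qquad |v|\le C|Av| .
\end{equation}

\subsection{Energy identities}

For a bounded operator $B:D(L)\to H$, put
\begin{equation}\label{nB}
\begin{split}
n_B(v)&=\sum_k\big(|Bb_kv|^2-\Re\la Bv,Bb_k^2v\ra\big)\\
&=\sum_k\big(|[B,b_k]v|^2-\Re\la Bv,[[B,b_k],b_k]v\ra\big).
\end{split}
\end{equation}
The second equality follows from $Bb^2=b^2B+2b[B,b]+[[B,b],b]$. Since $[L,b]=-2\nabla b\cdot\nabla-\Delta b$ and $[[L,b],b]=-2|\nabla b|^2$, we get from \eqref{basic} that
\begin{equation}\label{nA}
|n_A(v)|\le C|Av||v| .
\end{equation}
Write $m(t)=\E|y(t)|^2$ and $\cE(t)=\E|Ay(t)|^2$.

\begin{proposition}\label{p-energy}
Let $y$ solve \eqref{cl}, and let $y^0$ be the solution with the same datum and $a=0$. Almost surely, for all $t\ge0$,
\begin{equation}\label{mass}
|y_0|^2-|y(t)|^2=2\int_0^t\la ay,y\ra d\tau\le2\int_0^t\la ay^0,y^0\ra d\tau .
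\end{equation}
If $y_0\in D(L)$ and $B:D(L)\to H$ is bounded and commutes with $e^{tA}$, then
\begin{equation}\label{itoB}
\E|By(t)|^2+2\E\int_0^t\la aBy,By\ra d\tau=|By_0|^2+\E\int_0^tn_B(y)d\tau .
\end{equation}
Moreover, for $y_0\in D(L)$ and $t\ge t_0\ge0$,
\begin{equation}\label{growth}
\cE(t)^{1/2}\le\cE(t_0)^{1/2}+C(t-t_0)m(t_0)^{1/2}.
\end{equation}
\end{proposition}

\pf The process $w=By$ is a mild solution in $H$ of
$$
dw=\Big(iLw-aw-\frac12\sum_kBb_k^2y\Big)dt+i\sum_kBb_ky\,dW_k .
$$
It\^o's formula for $|e^{-itL}w|^2$ gives \eqref{itoB}. For $B=I$, both $n_B$ and the martingale term vanish, which gives the equality in \eqref{mass}. In the same way,
$$
0\le|y^0(t)-y(t)|^2=2\int_0^t\Re\la ay,y^0-y\ra d\tau .
$$
The inequality in \eqref{mass} follows by the Cauchy--Schwarz inequality. Finally, \eqref{nA} and \eqref{itoB} give $\cE'\le C(m\cE)^{1/2}$. Since $m$ is nonincreasing, \eqref{growth} follows. \epf

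\subsection{The absorption operator and its truncations}

Fix $\lambda\ge1$ and put $h=\lambda^{-1/2}$. Define self-adjoint operators $V$ and $Z$ by
$$
\la Vy_0,y_0\ra=\frac1\lambda\int_0^\infty e^{-t/\lambda}m(t)dt,\qquad Z=I-V .
$$
Thus $0\le Z\le I$, and $\la Zy_0,y_0\ra$ is the mean mass absorbed before an exponential time of mean $\lambda$. By the Markov property,
$$
\E\la Vy(t),y(t)\ra=\frac1\lambda\int_0^\infty e^{-\tau/\lambda}m(t+\tau)d\tau .
$$
Differentiate this at $t=0$, using It\^o's formula with $y_0\in D(L)$, and polarize. With $\cD Z=\frac12\sum_k[b_k,[b_k,Z]]$, we obtain
\begin{equation}\label{eqZ}
\la Zu,Av\ra+\la Au,Zv\ra=\la(\cD Z+h^2Z-2a)u,v\ra,\qquad u,v\in D(L).
\end{equation}

We want to bound $Z$ from below at energies of order $\lambda$. For $s\ge2$, put
\begin{equation}\label{defX}
X_s=I-h^4A^*A-sZ .
\end{equation}
This operator is self-adjoint, has compact resolvent and form domain $D(L)$, and satisfies $X_s\le I$. If $Y$ is self-adjoint, of finite rank, and has range in $D(L)$, we write $Y(x,x')$ for its kernel and $[L,Y]=LY-(LY)^*$.

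\begin{proposition}\label{p-trunc}
Let $0\le l\le\frac12$ and $Y=(X_s-l)_+$, and let $N$ be the rank of $Y$. Then $0\le Y\le I$, and
\begin{gather}
h^2|Av|\le|v|\ \mbox{ on the range of }Y,\qquad h^2\|L^{1/2}Y\|_2^2\le N\le Ch^{-d},\label{t1}\\
\int_{G\times G}|x-x'|^2|Y(x,x')|^2dxdx'+(s-1)\tr(aY)\le Ch^2N,\label{t2}\\
\|[L,Y]\|_2^2\le Cs^2N.\label{t3}
\end{gather}
The constant $C$ is independent of $s$, $l$ and $h$.
\end{proposition}

\pf Write $X=X_s$. Let $\{e_j\}$ be an orthonormal basis with $Xe_j=\tau_je_j$, and put $\beta_j=(\tau_j-l)_+\in[0,1]$. For $v$ in the range of $Y$ we have $\la Xv,v\ra\ge0$, that is,
\begin{equation}\label{loc}
h^4|Av|^2+s\la Zv,v\ra\le|v|^2 .
\end{equation}
By \eqref{basic}, $|\nabla v|^2\le\lambda|v|^2$ on this range. The min-max principle and Weyl's bound $\tr P_\lambda\le C\lambda^{d/2}$ now give \eqref{t1}.

For $u,v\in D(A^*A)$, the vectors $Au$ and $Av$ lie in $D(L)$. Hence \eqref{eqZ} and $A+A^*=-2a$ give
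\begin{equation}\label{eqX}
\la Xu,Av\ra+\la Au,Xv\ra=2(s-1)\la au,v\ra+2h^4\la aAu,Av\ra-s\la(\cD Z+h^2Z)u,v\ra .
\end{equation}
Let $X[\cdot,\cdot]$ be the form of $X$. Since $b_ke_j\in D(L)$, the following series converges absolutely:
\begin{align*}
d_j:=\sum_{k,i}(\tau_j-\tau_i)|\la b_ke_j,e_i\ra|^2
&=\sum_k\big(\Re X[e_j,b_k^2e_j]-X[b_ke_j,b_ke_j]\big)\\
&=h^4n_A(e_j)-s\la(\cD Z)e_j,e_j\ra .
\end{align*}
Suppose $\beta_j>0$ and take $u=v=e_j$ in \eqref{eqX}. The left side is $-2\tau_j\la ae_j,e_j\ra\le0$. By \eqref{nA} and \eqref{loc},
$$
d_j+2(s-1)\la ae_j,e_j\ra\le h^4n_A(e_j)+sh^2\la Ze_j,e_j\ra\le Ch^2 .
$$
Multiply by $\beta_j$ and sum over $j$. Since $(\beta_j-\beta_i)(\tau_j-\tau_i)\ge(\beta_j-\beta_i)^2$,
$$
\sum_j\beta_jd_j=\frac12\sum_{k,i,j}(\beta_j-\beta_i)(\tau_j-\tau_i)|\la b_ke_j,e_i\ra|^2\ge\frac12\sum_k\|[b_k,Y]\|_2^2 .
$$
The kernel of $[b_k,Y]$ is $(b_k(x)-b_k(x'))Y(x,x')$. Thus \eqref{noise} gives \eqref{t2}.

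Finally, $iL=A+a$ and $h^4|Au|^2\le|u|^2-\la Xu,u\ra$. So \eqref{eqX} implies
$$
|\la Xu,iLv\ra+\la iLu,Xv\ra|\le Cs(|u|+|Xu|)(|v|+|Xv|).
$$
Therefore the numbers
$$
B_{ij}=\frac{(\tau_i-\tau_j)\la Le_j,e_i\ra}{(1+|\tau_i|)(1+|\tau_j|)}
$$
form the matrix of an operator of norm at most $Cs$. If $\beta_j>0$, then
$$
|\beta_j-\beta_i|(1+|\tau_i|)(1+|\tau_j|)\le4|\tau_i-\tau_j|,
$$
as one sees by treating $\tau_i\ge-1$ and $\tau_i<-1$ separately. The entries $(\beta_j-\beta_i)\la Le_j,e_i\ra$ of $[L,Y]$ are thus bounded in modulus by $4|B_{ij}|$, and they vanish outside $N$ rows and $N$ columns. This proves \eqref{t3}. \epf

\subsection{Regularity of the kernels}

Extend the kernel of $Y$ by zero to $\R^{2d}$, and define the rescaled kernel
\begin{equation}\label{defU}
U(q,r)=h^dY\Big(q+\frac{hr}2,\,q-\frac{hr}2\Big).
\end{equation}
Then $\|U\|^2_{L^2}=h^d\|Y\|_2^2$. Let $\widehat U(\eta,\xi)$ be the Fourier transform of $U$ in $(q,r)$.

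\begin{proposition}\label{p-reg}
Let $Y$ and $N$ be as in Proposition \ref{p-trunc}. Suppose $sh\le1$, and put $n=h^dN$ and $\kappa=1/(12d+1)$. Then, for all $R\ge1$,
\begin{gather}
\|U\|^2_{L^2}+\|rU\|^2_{L^2}+\|\nabla_rU\|^2_{L^2}\le Cn,\label{r1}\\
\int_{|\eta|>R}|\widehat U|^2d\eta d\xi\le CnR^{-1/6},\label{r2}\\
h^d\|Y\|_2^2\le Cn^{1+\kappa}.\label{r3}
\end{gather}
The constant $C$ is independent of $s$, $l$ and $h$.
\end{proposition}

\pf Estimate \eqref{r1} follows from \eqref{t1}, \eqref{t2} and a change of variables. The rest of the proof has three steps.

{\bf Step 1}. We estimate the boundary traces. The kernel $Y=\sum_j\beta_je_j(x)\overline{e_j(x')}$ belongs to $H^2(G\times G)$ and vanishes on the boundary. Put $F=(\Delta_x-\Delta_{x'})Y$. By \eqref{t3}, $h^2\|F\|_{L^2}^2\le CN$.

Choose $\mu\in C^1(\overline G;\R^d)$ equal to the outer normal $\nu$ on $\Gamma$. Rellich's identity gives
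$$
\Big|2\Re\int_{G\times G}\Delta_xY\,\mu(x)\cdot\nabla_x\overline Y-\int_{\Gamma\times G}|\partial_{\nu_x}Y|^2\Big|\le C\|\nabla_xY\|_{L^2}^2 .
$$
Two integrations by parts give
$$
2\Re\int_{G\times G}\Delta_{x'}Y\,\mu(x)\cdot\nabla_x\overline Y=\int_{G\times G}(\operatorname{div}\mu)(x)|\nabla_{x'}Y|^2 .
$$
There are no boundary terms here, since $\nabla_xY=0$ for $x'\in\Gamma$ and $\nabla_{x'}Y=0$ for $x\in\Gamma$. Subtracting and using \eqref{t1}, we get
\begin{equation}\label{hidden}
h^2\int_{\Gamma\times G}|\partial_{\nu_x}Y|^2\le CN .
\end{equation}
By symmetry, the same bound holds in $x'$.

{\bf Step 2}. We prove \eqref{r2}. On $\R^{2d}$, the extended kernel satisfies
$$
(\Delta_x-\Delta_{x'})Y=F-(\partial_{\nu_x}Y)\delta_\Gamma(x)+(\partial_{\nu_{x'}}Y)\delta_\Gamma(x'),
$$
and $\nabla_q\cdot\nabla_r=\frac h2(\Delta_x-\Delta_{x'})$. The contribution of $F$ to $\nabla_q\cdot\nabla_rU$ has $L^2$ norm at most $Cn^{1/2}$. The contribution of the first boundary term, tested against $\psi(q,r)$, is at most
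$$
h\|\partial_{\nu_x}Y\|_{L^2(\Gamma\times G)}\Big(h^d\int_{\R^d}\int_\Gamma\Big|\psi\Big(x-\frac{hr}2,r\Big)\Big|^2d\Gamma(x)dr\Big)^{1/2}\le Cn^{1/2}\|\psi\|_{L^2_rH^{3/4}_q}.
$$
Here we used \eqref{hidden} and the trace theorem on translates of $\Gamma$. The second boundary term is estimated in the same way. Consequently,
$$
\int(1+|\eta|^2)^{-3/4}|\eta\cdot\xi|^2|\widehat U|^2d\eta d\xi\le Cn .
$$
Let $w>0$. The integral of $|\widehat U|^2$ over $\{|\eta|>R,\ |\eta\cdot\xi|\ge w|\eta|\}$ is then at most $Cnw^{-2}R^{-1/2}$. On $\{|\eta\cdot\xi|<w|\eta|\}$, apply the one-dimensional inequality $\sup|f|^2\le\|f\|_{L^2}\|f'\|_{L^2}$ in the variable $\xi$, along the direction of $\eta$. The integral over this set is at most $2w\|\widehat U\|_{L^2}\|\nabla_\xi\widehat U\|_{L^2}\le Cnw$. The choice $w=R^{-1/6}$ gives \eqref{r2}.

{\bf Step 3}. For every $r$, the Cauchy--Schwarz inequality gives $\int|U(q,r)|dq\le h^d\sum_j\beta_j\le n$. So the Fourier transform of $U$ in $q$ alone is bounded by $Cn$. We use this bound on $\{|\eta|\le R,\ |r|\le R\}$, and \eqref{r1} and \eqref{r2} elsewhere. This gives
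$$
\|U\|_{L^2}^2\le C\big(R^{2d}n^2+nR^{-1/6}\big).
$$
For $0<n\le1$, take $R=n^{-6\kappa}$ to get \eqref{r3}. For other values of $n$, \eqref{r3} follows from \eqref{r1}. \epf

\section{A uniform absorption estimate}\label{sec3}

This section shows that a fixed fraction of the mass is absorbed in a time of order $\lambda$. The damping only has to act on a fixed fraction of the states of energy below $\lambda/2$, and it may be as weak as $\lambda^{-1}$.

\begin{theorem}\label{th-key}
Let $M,\theta>0$. There are $\delta\in(0,\frac18]$, $K\ge1$ and $\lambda_0\ge1$, depending only on $G$, $\{b_k\}$, $M$ and $\theta$, with the following property. Let $\lambda\ge\lambda_0$, and let $a$ and $O$ be self-adjoint operators on $H$ such that
\begin{equation}\label{hyp}
0\le O\le I,\qquad \lambda^{-1}O\le a\le MI,\qquad \tr(OP_{\lambda/2})\ge\theta\lambda^{d/2}.
\end{equation}
Then, for every $y_0\in D(L)$, the solution to \eqref{cl} satisfies
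\begin{equation}\label{key}
\E|y(K\lambda)|^2\le(1-\delta)|y_0|^2+\lambda^{-2}|Ay_0|^2 .
\end{equation}
\end{theorem}

\pf We show that $X_s\le\frac12I$ for a suitable fixed $s$ and all small $h$. There are five steps.

{\bf Step 1}. We claim that there is $\varepsilon_0>0$, depending only on $G$, $\{b_k\}$ and $M$, such that
\begin{equation}\label{dg1}
sh\le1\ \mbox{ and }\ h^d\|(X_s)_+\|_2^2\le\varepsilon_0\quad\Longrightarrow\quad X_s\le\tfrac12I .
\end{equation}
Put $l_j=\frac12-2^{-j-2}$ and $n_j=h^d\operatorname{rank}(X_s-l_j)_+$. Then $n_0\le16\varepsilon_0$. By \eqref{r3},
$$
n_{j+1}\le4^{j+3}h^d\|(X_s-l_j)_+\|_2^2\le C_14^jn_j^{1+\kappa}.
$$
If $C_1(16\varepsilon_0)^\kappa\le4^{-1/\kappa}$, induction gives $n_j\le4^{-j/\kappa}n_0$. Since $h^{-d}n_j$ is an integer, $n_j=0$ for large $j$. This proves \eqref{dg1}.

{\bf Step 2}. We claim that there are $s\ge2$ and $h_0\in(0,1/s]$ such that
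\begin{equation}\label{dg2}
h^d\|(X_s)_+\|_2^2\le\varepsilon_0\quad\mbox{whenever $h\le h_0$ and \eqref{hyp} holds.}
\end{equation}
The proof occupies Steps 2--4.

Suppose the claim is false. For each integer $p\ge2$, there are then $h_p\le1/p$ and operators $a_p,O_p$ satisfying \eqref{hyp} for which the inequality fails with $s=p$. Let $Z_p$ and $X_{s,p}$ be the corresponding operators, and put $Y_{s,p}=(X_{s,p})_+$. By the min-max principle, the eigenvalues of $X_{s,p}$ are nonincreasing in $s$. Hence
\begin{equation}\label{contra}
h_p^d\|Y_{s,p}\|_2^2>\varepsilon_0\qquad\mbox{for all integers }2\le s\le p .
\end{equation}

Let $U_{s,p}$ be the rescaled kernel of $Y_{s,p}$. It vanishes for $q$ outside a fixed bounded set. By \eqref{t1}, \eqref{r1}, \eqref{r2} and the Kolmogorov--Riesz theorem, these kernels form a relatively compact subset of $L^2(\R^{2d})$. Pass to a diagonal subsequence along which $U_{s,p}\to U_s$ in $L^2$ for every integer $s\ge2$. Put
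$$
f_s(q,\xi)=\int U_s(q,r)e^{-ir\cdot\xi}dr .
$$
Then $f_s=0$ for $q\notin\overline G$, and
\begin{equation}\label{lim}
\|f_s\|_{L^2}^2\ge(2\pi)^d\varepsilon_0,\qquad\|\nabla_\xi f_s\|_{L^2}\le C,\qquad\xi\cdot\nabla_qf_s=0\ \mbox{ in }G\times\R^d,
\end{equation}
with $C$ independent of $s$. The first two assertions come from \eqref{contra} and \eqref{r1}. For the third, fix a compact subset of $G\times\R^d$. For large $p$, both points $q\pm h_pr/2$ lie in $G$ when $(q,r)$ is in this set. By \eqref{t3}, the $L^2$ norm of $\nabla_q\cdot\nabla_rU_{s,p}$ on this set is at most $Csh_p$, which tends to zero.

{\bf Step 3}. We identify $f_s$ by testing on wave packets. We drop the index $p$ from $h$ and $A$. Fix $g_0\in C_0^\infty(\R^d)$ with $\|g_0\|_{L^2}=1$, and put
$$
g(x)=g_{q,\xi}(x)=h^{-d/4}g_0\Big(\frac{x-q}{\sqrt h}\Big)e^{ix\cdot\xi/h}.
$$
Regard $Y_{s,p}$ as an operator on $L^2(\R^d)$. Then $(Y_{s,p}g)(x)=\int U_{s,p}(x-hr/2,r)g(x-hr)dr$. Put $x=q+\sqrt h\,w$ and use Plancherel's theorem in $\xi$. This gives
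\begin{align*}
&\int\|Y_{s,p}g_{q,\xi}-f_s(q,\xi)g_{q,\xi}\|_{L^2}^2dqd\xi\\
&\quad=(2\pi)^d\int\Big|U_{s,p}\Big(q+\sqrt h\,w-\frac{hr}2,r\Big)g_0(w-\sqrt h\,r)-U_s(q,r)g_0(w)\Big|^2dwdrdq .
\end{align*}
The right side tends to zero, since $U_{s,p}\to U_s$ and translations are continuous in $L^2$. After passing to a further subsequence, we have, for a.e. $(q,\xi)\in G\times\R^d$ and every $s$,
\begin{equation}\label{packet}
Y_{s,p}g-f_s(q,\xi)g\to0\quad\mbox{in }L^2 .
\end{equation}

Fix such a point $(q,\xi)$. For large $p$ we have $g\in C_0^\infty(G)$, and
$$
h^2Ag=i|\xi|^2g+o(1),\qquad h^2A^*g=-i|\xi|^2g+o(1)\qquad\mbox{in }H .
$$
Along a subsequence, which may depend on $(q,\xi)$ but not on $s$, $\la Z_pg,g\ra$ converges to some $\zeta\in[0,1]$. The form inequalities $Y_{s,p}\ge0$ and $Y_{s,p}\ge X_{s,p}$ give
$$
f_s(q,\xi)\ge(1-|\xi|^4-s\zeta)_+ .
$$
Next, $X_{s,p}Y_{s,p}=Y_{s,p}^2$, so
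$$
|Y_{s,p}g|^2=\la Y_{s,p}g,g\ra-\la h^2AY_{s,p}g,h^2Ag\ra-s\la Z_pY_{s,p}g,g\ra .
$$
By \eqref{t1}, $|h^2AY_{s,p}g|\le1$. Hence
$$
\la h^2AY_{s,p}g,h^2Ag\ra=\la Y_{s,p}g,i|\xi|^2h^2A^*g\ra+o(1)=|\xi|^4f_s(q,\xi)+o(1).
$$
Using \eqref{packet}, we obtain $f_s^2=f_s\,(1-|\xi|^4-s\zeta)$ at $(q,\xi)$. Together with the lower bound above, this gives
\begin{equation}\label{ident}
f_s(q,\xi)=(1-|\xi|^4-s\zeta)_+\qquad\mbox{for every }s .
\end{equation}

{\bf Step 4}. Put $f_*(\xi)=(1-|\xi|^4)_+$. By \eqref{ident}, $f_s$ decreases to a function $f_\infty$ as $s\to\infty$, almost everywhere and in $L^2$. At almost every point, $f_\infty(q,\xi)$ is either $0$ or $f_*(\xi)$. The three properties \eqref{lim} pass to $f_\infty$.

For a.e. $q$, the function $f_\infty(q,\cdot)/f_*$ is locally $H^1$ on the unit ball and takes only the values $0$ and $1$. It is therefore constant. So $f_\infty=\chi_E(q)f_*(\xi)$ for a measurable set $E\subset G$. The transport equation in \eqref{lim} gives $\nabla\chi_E=0$ in $G$. Since $G$ is connected and $f_\infty\ne0$, we have $E=G$ up to a null set. As $f_\infty\le f_s\le f_*$, it follows that $f_s=\chi_Gf_*$ for every $s$.

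The compactness argument of Step 2 and the argument of Step 3 also apply with $a=0$, where $Z=0$. They show that the rescaled kernels of $Y_{*,p}=(I-h_p^4L^2)_+$ have the same limit as $U_{s,p}$. Thus
$$
h_p^d\|Y_{s,p}-Y_{*,p}\|_2^2\to0\qquad\mbox{for every }s .
$$
By \eqref{hyp}, \eqref{t1} and \eqref{t2},
$$
h_p^d\|O_p^{1/2}Y_{s,p}\|_2^2\le h_p^d\tr(O_pY_{s,p})\le h_p^{d-2}\tr(a_pY_{s,p})\le\frac C{s-1}.
$$
On the other hand, $Y_{*,p}^2\ge\frac9{16}P_{\lambda/2}$ with $\lambda=h_p^{-2}$, so $h_p^d\|O_p^{1/2}Y_{*,p}\|_2^2\ge\frac9{16}\theta$. For large $s$ these statements are incompatible. This proves \eqref{dg2}.

{\bf Step 5}. Take $s$ and $h_0$ from \eqref{dg2}, and put $\lambda_0=h_0^{-2}$. By \eqref{dg1}, $X_s\le\frac12I$, which means that
\begin{equation}\label{Vbound}
\la Vv,v\ra\le\Big(1-\frac1{2s}\Big)|v|^2+\frac1{s\lambda^2}|Av|^2,\qquad v\in D(L).
\end{equation}
Since $m$ is nonincreasing, $(1-e^{-K})m(K\lambda)\le\la Vy_0,y_0\ra$. Taking $\delta=e^{-K}=1/(4s)$ gives \eqref{key}. \epf

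To verify \eqref{hyp}, we use two classical facts about an orthonormal basis $\{\varphi_j\}$ with $L\varphi_j=\omega_j\varphi_j$. There are constants $c_d,c_d'>0$ such that
\begin{align}
\lim_{\lambda\to\infty}\lambda^{-d/2}\sum_{\omega_j\le\lambda}|\varphi_j(x)|^2&=c_d&&\mbox{for every }x\in G,\label{weyl}\\
\lim_{\lambda\to\infty}\lambda^{-1-d/2}\sum_{\omega_j\le\lambda}|\partial_\nu\varphi_j(x)|^2&=c_d'&&\mbox{for every $x\in\Gamma$, if $\Gamma$ is $C^\infty$.}\label{ozawa}
\end{align}
The first is the local Weyl law \cite[Section 17.5]{Ho}, and the second is due to Ozawa \cite{Oz}. By \eqref{weyl} and Fatou's lemma, multiplication by $\alpha^2/|\alpha|^2_{L^\infty}$ satisfies the trace condition in \eqref{hyp} for some $\theta>0$ and all large $\lambda$.

\section{Stabilization of the controlled stochastic Schr\"odinger equation}\label{sec4}

We now apply Theorem \ref{th-key} to \eqref{sys}. Recall that $D(L^{\sigma/2})=H^\sigma(G)$ for $0\le\sigma<\frac12$.

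\begin{theorem}\label{th-stab}
Let $\alpha\in L^\infty(G;\R)$ be nonzero. There are $\gamma\in(0,\frac12)$ and $C,\lambda_0>0$ such that the solution to \eqref{sys} with $u=-z$ satisfies
\begin{equation}\label{decay1}
\E|y(t)|^2\le C\Big(\frac\lambda t\Big)^\gamma\big(|y_0|^2+\lambda^{-2}|Ly_0|^2\big)
\end{equation}
for all $y_0\in D(L)$, $\lambda\ge\lambda_0$ and $t>0$. Moreover, for $0<\sigma<\gamma$ and $y_0\in H^\sigma(G)$,
\begin{equation}\label{decay2}
\E\sup_{t\ge0}\,(1+t)^\sigma|y(t)|^2\le C_\sigma|y_0|^2_{H^\sigma(G)} .
\end{equation}
\end{theorem}

\pf Theorem \ref{th-key} applies to $a=\alpha^2$ for all $\lambda\ge\lambda_0$, if $\lambda_0$ is large enough.

{\bf Step 1}. Let $\Lambda\ge2$ be a constant to be chosen. Put $t_0=0$, $t_{n+1}=t_n+K\Lambda^n\lambda$, and
$$
m_n=m(t_n),\qquad v_n=(\Lambda^n\lambda)^{-2}\cE(t_n),\qquad w_n=m_n+2v_n .
$$
By the Markov property, \eqref{key} and \eqref{growth},
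\begin{equation}\label{rec}
m_{n+1}\le(1-\delta)m_n+v_n,\qquad v_{n+1}\le\Lambda^{-2}(2v_n+CK^2m_n).
\end{equation}
Fix $\Lambda$ so large that these imply $w_{n+1}\le(1-\delta/2)w_n$. Define $\gamma$ by $\Lambda^{-\gamma}=1-\delta/2$. Then $m_n\le\Lambda^{-\gamma n}w_0$ and $t_n\le K\Lambda^n\lambda$. Since $m$ is nonincreasing, \eqref{decay1} follows.

{\bf Step 2}. Write $y_0=\sum_{j\ge0}y_{0,j}$, where $y_{0,0}=P_{\lambda_0}y_0$ and $y_{0,j}=(P_{2^j\lambda_0}-P_{2^{j-1}\lambda_0})y_0$. Put $c_j=2^{j\sigma/2}|y_{0,j}|$, so that $\sum_jc_j^2\le C|y_0|^2_{H^\sigma(G)}$. Apply \eqref{mass} and \eqref{decay1}, with $\lambda=2^j\lambda_0$, to each piece. For $n\ge0$ this gives
$$
2^{n\sigma/2}m(2^n)^{1/2}\le C\sum_j\min\big\{2^{(n-j)\sigma/2},\,2^{(j-n)(\gamma-\sigma)/2}\big\}c_j .
$$
By Young's inequality, $\sum_n2^{n\sigma}\E|y(2^n)|^2\le C_\sigma\sum_jc_j^2$. Almost surely $|y(t)|$ is nonincreasing, so \eqref{decay2} follows. \epf

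The time scale in \eqref{decay1} and the exponent in \eqref{decay2} are optimal in general.

\begin{theorem}\label{th-sharp}
Let $G$ be the unit disc, and let $\alpha\in C_0^\infty(G;\R)$ be radial. There are normalized eigenfunctions of $L$, with eigenvalues $\lambda\to\infty$, with the following property. The solutions $y$ and $y^0$ to \eqref{sys} starting from them, with $u=-z$ and $u=0$ respectively, satisfy
\begin{equation}\label{sharp}
\E|y(t)|^2\ge1-C\frac{1+t}\lambda,\qquad\E|\alpha y^0(t)|^2\le C\frac{1+t}\lambda,\qquad0\le t\le\lambda .
\end{equation}
In particular, for every $\sigma\ge0$,
$$
\limsup_{t\to\infty}\ t^\sigma\sup\big\{\E|y(t)|^2:\ |L^{\sigma/2}y_0|\le1\big\}>0 .
$$
\end{theorem}

\pf Let $\Theta=-i(x_1\partial_2-x_2\partial_1)$, and let $y_0$ be the lowest normalized eigenfunction of $L$ with $\Theta y_0=ny_0$. Its eigenvalue $\lambda$ is the square of the first positive zero of the Bessel function $J_n$. Hence $\lambda/n^2\to1$ as $n\to\infty$ (see \cite[Chapter XV]{Wa}).

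Let $\alpha$ be supported in $\{|x|\le r_0\}$ with $r_0<1$. For $v\in D(L)$ supported in this set,
$$
\la Lv,v\ra\ge r_0^{-2}|\Theta v|^2\ge r_0^{-2}\big(n^2|v|^2-2n|v||(\Theta-n)v|\big).
$$
For large $n$, it follows that $\lambda|v|\le C\big(|(L-\lambda)v|+\lambda^{1/2}|(\Theta-n)v|\big)$.

Let $a$ be either $\alpha^2$ or $0$, and put $B_1=A-i\lambda$ and $B_2=\lambda^{1/2}(\Theta-n)$. Taking $v=\alpha y$, where $y$ solves \eqref{cl}, we get
\begin{equation}\label{ell}
\lambda^2|\alpha y|^2\le C\big(|\alpha B_1y|^2+|\alpha B_2y|^2+|\nabla y|^2\big).
\end{equation}
Both $B_j$ commute with $e^{tA}$, and $|B_1y_0|\le C$ and $B_2y_0=0$. For $t\le\lambda$, \eqref{growth} gives $\cE(t)\le C\lambda^2$. By \eqref{basic} and \eqref{nB}, both $\E|\nabla y|^2$ and $\E|n_{B_j}(y)|$ are then at most $C\lambda$. So \eqref{itoB} gives
$$
\E|B_jy(t)|^2+2\E\int_0^t\la aB_jy,B_jy\ra d\tau\le C\lambda(1+t),\qquad j=1,2 .
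$$
For $a=0$, this and \eqref{ell} give the second estimate in \eqref{sharp}. For $a=\alpha^2$, integrate \eqref{ell} in time and use \eqref{mass} to get the first. The last assertion follows by taking $t=c\lambda$ with $c$ small. \epf

Condition \eqref{noise} requires at least $d$ Brownian motions. In \cite{Lu15} there is a single one, and its coefficient may depend on time. The same stabilization can occur with such a noise.

\begin{corollary}\label{cor}
Suppose the family $\{b_k\}_{k\ge1}$ is finite, and put $b(t,x)=\sqrt2\sum_k\cos(kt^4)b_k(x)$. Theorem \ref{th-stab} remains true if the noise in \eqref{sys} is replaced by $iby\circ dW(t)$, with one Brownian motion $W$.
\end{corollary}

\pf Estimates \eqref{mass} and \eqref{growth} hold with the same proof. Keep the operator $V$ of the autonomous system, and put $F(t)=\E\la Vy(t),y(t)\ra$ for the new solution $y$. By \eqref{eqZ} and It\^o's formula,
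$$
F'=\frac{F-m}\lambda-\frac12\sum_{k,l}g_{kl}F_{kl},
$$
where $g_{kl}(t)=2\cos(kt^4)\cos(lt^4)-\delta_{kl}$ and $F_{kl}=\E\la[b_k,[b_l,V]]y,y\ra$. Each $g_{kl}$ has a primitive that is $O(t^{-3})$ for $t\ge1$. Also $|F_{kl}|\le Cm$ and $|F_{kl}'|\le C(m\cE)^{1/2}$.

Multiply by $e^{-(t-\tau)/\lambda}$, integrate over $(\tau,\infty)$, and integrate by parts in the last term. By \eqref{growth}, for $\tau\ge1$,
$$
\frac1\lambda\int_\tau^\infty e^{-(t-\tau)/\lambda}m(t)dt\le F(\tau)+C\tau^{-3}\lambda^2\big(m(\tau)+\lambda^{-2}\cE(\tau)\big).
$$
Now repeat the proof of Theorem \ref{th-stab}, starting from $t_0=\lambda$. Then $\Lambda^n\lambda\le\Lambda t_n$, and \eqref{growth} gives $w_0\le C(|y_0|^2+\lambda^{-2}|Ly_0|^2)$. By \eqref{Vbound}, the first inequality in \eqref{rec} holds with an extra term $C\Lambda^2\lambda^{-1}w_n$. For large $\lambda_0$ we get $w_{n+1}\le(1-\delta/4)w_n$, and the rest is unchanged. \epf

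\section{Interior and boundary observability of the stochastic Schr\"odinger equation}\label{sec5}

In this section, $y$ denotes the solution to \eqref{sys} with $u=0$ and $y_0\in D(L)$.

\begin{theorem}\label{th-obs}
{\rm(i)} Let $G_0\subset G$ have positive measure. There are $C,T_0>0$ such that for all $T\ge T_0$ and $y_0\in D(L)$,
\begin{equation}\label{obs1}
|y_0|^2\le\frac CT\,\E\int_0^T\!\!\int_{G_0}|y|^2dxdt+\frac C{T^2}|\Delta y_0|^2 .
\end{equation}
{\rm(ii)} Let $\Gamma$ be $C^\infty$, and let $\Gamma_0\subset\Gamma$ have positive surface measure. There are $C,T_0>0$ such that for all $T\ge T_0$ and $y_0\in D(L)$,
\begin{equation}\label{obs2}
|y_0|^2\le\frac C{T^2}\,\E\int_0^T\!\!\int_{\Gamma_0}\Big|\frac{\partial y}{\partial\nu}\Big|^2d\Gamma dt+\frac C{T^2}|\Delta y_0|^2 .
\end{equation}
\end{theorem}

\begin{remark}
If $y_0=P_\lambda y_0$, the last terms are absorbed once $T$ exceeds a fixed multiple of $\lambda$. By the second estimate in \eqref{sharp}, a time of order $\lambda$ is in general necessary for a uniform lower bound on the time average in \eqref{obs1}.
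\end{remark}

\pf[Proof of Theorem \ref{th-obs}] There are three steps.

{\bf Step 1}. Suppose $0\le O\le I$ and $\tr(OP_{\lambda/2})\ge\theta\lambda^{d/2}$. Apply Theorem \ref{th-key} with $a=\lambda^{-1}O$ and $M=1$, and bound the absorbed mass by \eqref{mass}. For $\lambda\ge\lambda_0$ this gives
\begin{equation}\label{obsO}
\delta|y_0|^2\le\frac2\lambda\,\E\int_0^{K\lambda}\la Oy,y\ra dt+C\lambda^{-2}|Ly_0|^2 .
\end{equation}
Taking $O=\chi_{G_0}$ and $\lambda=T/K$ proves (i).

{\bf Step 2}. For (ii), we construct a bounded operator $O$ that is dominated by the boundary output. Put $\cN v=\partial_\nu v|_{\Gamma_0}$, and write $|\cdot|_0$ for the norm of $L^2(\Gamma_0)$. Put $\|v\|_h^2=|v|^2+h^2|\nabla v|^2$. The multiplier identity for the Schr\"odinger group (see \cite{Ma}) gives
\begin{equation}\label{adm}
h\int_0^h|\cN e^{i\tau L}v|_0^2d\tau\le Ch\big(h|\nabla v|^2+|v||\nabla v|\big)\le C\|v\|_h^2 .
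\end{equation}
Fix a nonzero $\psi\in C_0^\infty(0,1)$ with $\psi\ge0$, and let $\widehat\psi(\omega)=\int\psi(\tau)e^{-i\tau\omega}d\tau$. For $v\in D(L)$, define
\begin{align*}
Q(v)&=h\int_{-\lambda}^\lambda\Big|\int_0^h\psi(\tau/h)e^{-i\tau\omega}\cN e^{i\tau L}v\,d\tau\Big|_0^2d\omega\\
&=h^3\int_{-\lambda}^\lambda\big|\cN\widehat\psi\big(h(\omega-L)\big)v\big|_0^2d\omega .
\end{align*}
By Plancherel's theorem, $Q(v)\le Ch\int_0^h|\cN e^{i\tau L}v|_0^2d\tau$. By \eqref{adm}, $Q(v)\le C|v|^2$ if $v=P_{2\lambda}v$. If $P_{2\lambda}v=0$ and $|\omega|\le\lambda$, the bound $|\cN w|_0\le C|Lw|$ gives
$$
\big|\cN\widehat\psi\big(h(\omega-L)\big)v\big|_0\le C\sup_{\rho>2\lambda}\rho(h\rho)^{-4}|v|\le Ch^2|v|,
$$
so $Q(v)\le Ch^5|v|^2$. Thus, for a small $c_0>0$ independent of $\lambda$, the form $c_0Q$ defines an operator $O$ with
\begin{equation}\label{Odom}
0\le O\le I,\qquad\la Ov,v\ra\le h\int_0^h|\cN e^{i\tau L}v|_0^2d\tau .
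\end{equation}
For $\omega_j\le\lambda/2$, the second formula for $Q$ gives $\la O\varphi_j,\varphi_j\ra\ge ch^2|\cN\varphi_j|_0^2$. By \eqref{ozawa} and Fatou's lemma, $\tr(OP_{\lambda/2})\ge\theta\lambda^{d/2}$ for some $\theta>0$ and all large $\lambda$.

{\bf Step 3}. Fix $t\in[0,K\lambda]$, and put $R(\tau)=y(t+\tau)-e^{i\tau L}y(t)$. Then
$$
R(\tau)=\sum_k\int_t^{t+\tau}e^{i(t+\tau-\rho)L}\Big(ib_ky(\rho)dW_k(\rho)-\frac12b_k^2y(\rho)d\rho\Big).
$$
Apply It\^o's isometry to the stochastic integral and the Cauchy--Schwarz inequality to the other one. By Fubini's theorem, \eqref{adm}, \eqref{basic} and \eqref{growth},
$$
h\,\E\int_0^h|\cN R(\tau)|_0^2d\tau\le C\int_t^{t+h}\E\|y(\rho)\|_h^2d\rho\le Ch\big(|y_0|^2+\lambda^{-2}|Ly_0|^2\big).
$$
Combine this with \eqref{Odom} and integrate in $t$. We obtain
$$
\frac1\lambda\,\E\int_0^{K\lambda}\la Oy,y\ra dt\le\frac2{\lambda^2}\,\E\int_0^{K\lambda+1}|\cN y|_0^2dt+Ch\big(|y_0|^2+\lambda^{-2}|Ly_0|^2\big).
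$$
Insert this in \eqref{obsO} and take $\lambda=(T-1)/K$. For large $T$, the term $Ch|y_0|^2$ is absorbed, and \eqref{obs2} follows. \epf

\section{Further comments and open problems}\label{sec6}

The results above leave several questions open.

\begin{itemize}
\item {\bf The best rate for smooth data.}

The exponent $\gamma$ comes from a compactness argument and is not explicit. Theorems \ref{th-stab} and \ref{th-sharp} match only for $\sigma<\gamma$. Since the noise drives even smooth data to high energies, we expect the rate to saturate for large $\sigma$ when there is stable trapping. We have not proved this.

\item {\bf Degenerate noise.}

Corollary \ref{cor} uses a rapidly varying coefficient. We do not know whether one Brownian motion with a generic time-independent coefficient suffices when $d\ge2$. Our method would need a subelliptic version of Proposition \ref{p-reg}, valid up to the boundary.

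\item {\bf Boundary feedback.}

We have treated boundary observation, but our feedback acts in the interior. For a dissipative boundary condition, multiplication by $b_k$ does not in general preserve the domain of the generator. The barrier in \eqref{defX} would therefore have to be replaced.

\item {\bf Other conservative systems.}

It is natural to ask which conservative noises improve the logarithmic decay of locally damped wave and plate equations. For the wave equation, a potential has little effect on high frequencies, so a noise of transport type seems more appropriate.
\end{itemize}

\end{document}
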